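\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.0in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Lemma}[theorem]{Lemma}
\newtheorem{Corollary}[theorem]{Corollary}
\newtheorem{Conjecture}[theorem]{Conjecture}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}\ }
\newcommand{\done}{\hfill$\Box$\medskip}

\title{The Affine Embeddings Conjecture under Weak Separation or Commensurability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $F,E\subset\R^d$ be self similar sets, where $F$ is not a point and embeds affinely into $E$. Feng, Huang and Rao conjectured that if the sets are totally disconnected, then each contraction ratio of $F$ is a product of non-negative rational powers of the ratios of $E$. We prove this in every dimension when $E$ satisfies the weak separation condition, and in particular under the open set condition. It suffices that $E$ contains no line segment, which is also necessary. No homogeneity or Diophantine assumption is made. On the line we also prove the conjecture with no separation condition, when $\dim_H E<1$ and the ratios of $E$ are powers of a single number.
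\end{abstract}

\section{Introduction}

An affine embedding of $F\subset\R^d$ into $E\subset\R^d$ is an invertible affine map $g$ with $g(F)\subseteq E$. We study the arithmetic constraints that such a map imposes when both sets are self similar. Throughout, $F$ and $E$ have more than one point and are the attractors of finite systems of contracting similarities $\Phi=\{\phi_i\}$ and $\Psi=\{\psi_j\}$, with ratios $\alpha_i$ and $\beta_j$ in $(0,1)$. The remaining definitions appear in Section 2.

\begin{Conjecture}[Feng, Huang and Rao \cite{FHR}]\label{conj}
If $E$ and $F$ are totally disconnected and $F$ embeds affinely into $E$, then for each $i$
\begin{equation}\label{eq:conj}
\alpha_i=\prod_j\beta_j^{t_{i,j}}\qquad\text{for some rational numbers } t_{i,j}\ge0 .
\end{equation}
\end{Conjecture}

Our main result settles the Conjecture under the weak separation condition (WSC). This condition follows from the open set condition (OSC), and hence from the strong separation condition (SSC).

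\begin{theorem}\label{main}
Let $d\ge1$. Suppose that $\Psi$ satisfies the WSC and that $E$ contains no line segment. If $F$ embeds affinely into $E$, then \eqref{eq:conj} holds for every $i$.
\end{theorem}

Nothing is assumed about $\Phi$, or about the orthogonal parts of the maps. The condition on segments cannot be weakened, since every central Cantor set embeds into a segment. Our second result allows arbitrary overlaps.

\begin{theorem}\label{overlap}
Let $d=1$. Suppose that $\dim_HE<1$ and that all the $\beta_j$ are integer powers of one $\beta\in(0,1)$, as happens when $\Psi$ is homogeneous. If $F$ embeds affinely into $E$, then $\log\alpha_i/\log\beta\in\mathbb{Q}$ for every $i$.
\end{theorem}

The main cases known before are the following. Each assumes the OSC or the SSC for $\Psi$, together with a further restriction.
\begin{enumerate}
\item For homogeneous $\Psi$ with the SSC, the Conjecture was proved in \cite{FHR} when $\dim_HE<1/2$. Algom \cite{A} proved it on the line when $\Phi$ has the OSC, $\dim_H F\le s<1$ and $\dim_HE-\dim_HF<\delta(s)$. See \cite{A2} for the plane.
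\item The solutions of Furstenberg's intersection conjecture by Shmerkin \cite{Sh} and Wu \cite{Wu} give the case where $d=1$, $\dim_HE<1$, and $\Psi$ is homogeneous with the OSC.
\item Feng and Xiong \cite{FX} treated non-homogeneous $\Psi$ with the SSC in $\R^d$, when $\dim_HE$ is below a threshold that is at most $1/4$. See also \cite{Ba}.
\item For strongly separated sets on the line, and allowing exponents of either sign in \eqref{eq:conj}, Algom, Hochman and Wu \cite{AHW} raised that threshold, and proved the Conjecture under a Diophantine condition that covers algebraic ratios and almost all ratios. Under a condition of the same kind, Shmerkin and Usuki \cite{SU} obtained Furstenberg's intersection bound for sets on the line with the OSC.
\end{enumerate}
To our knowledge the general case was open even for $d=1$ and the SSC, where it is Conjecture 1.1 of \cite{AHW}.

We now describe the proofs. That of Theorem \ref{main} is elementary. As in \cite{FHR,FX,AHW}, we magnify an embedding around smaller and smaller cylinders of $F$, and obtain a tree of embeddings. Those papers go on to show that the set of scaling constants so obtained is large. We use only that the constants do not repeat along a branch. It follows that, at most vertices, exponentially many of the descendants $n$ generations later are distinct. A typical descendant then has neighbours at a number of different scales that is linear in $n$. Passing to a neighbour causes a tiny displacement, which grows under further magnification. By averaging over many values of $n$, we find many disjoint portions of one branch whose displacements reach a prescribed size at the same moment. These displacements add up to a long approximate arithmetic progression in $E$, and the WSC turns such progressions into a segment.

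The idea of collecting, at a single scale, the contributions of blocks of very different lengths is taken from the theory of self similar measures: see \cite{BV} and the recent proofs of the exact overlaps conjecture \cite{OAI,KK}. Progressions were built from near coincidences of maps in \cite{FHOR}. To work under the WSC we adapt the maximal multiplicity argument of Schief \cite{Sc} and Feng and Lau \cite{FL}.

Without the WSC, approximate progressions give no contradiction. For Theorem \ref{overlap} we pass instead to a stationary process, following Furstenberg \cite{Fu}. We show that close pairs of partial sums would make a measure of dimension less than one nearly translation invariant. The close pairs are supplied by an entropy inequality from \cite{KK,OAI}, which is not used in Theorem \ref{main}.

We close with two consequences. The first extends the logarithmic commensurability theorems of Feng and Wang \cite{FW} (homogeneous systems on the line with the OSC) and of Elekes, Keleti and M\'ath\'e \cite{EKM} (the SSC).

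\begin{Corollary}\label{LCT}
Let $\Psi$ and $E$ be as in Theorem \ref{main} or Theorem \ref{overlap}. If a contracting similarity $g$ maps $E$ into itself, then its ratio is a product of non-negative rational powers of the $\beta_j$.
\end{Corollary}

Indeed, $E$ is also the attractor of $\Phi=\Psi\cup\{g\}$. For the second, recall Theorem 1.1 of \cite{FHR}: if $\Phi$ and $\Psi$ satisfy the OSC and $F$ has no affine embedding into $E$, then the inequality displayed below holds. Theorem \ref{main} therefore gives:

\begin{Corollary}
Suppose that $\Phi$ and $\Psi$ satisfy the OSC, that $E$ contains no segment, and that \eqref{eq:conj} fails for some $i$. Then, with $g$ ranging over the $C^1$ diffeomorphisms of $\R^d$,
\[
\sup_g\ \dim_H\big(g(F)\cap E\big)<\dim_HF .
\]
\end{Corollary}

\section{Preliminaries}

\subsection{Self similar sets}

For a word $w=w_1\dots w_n$ put $\psi_w=\psi_{w_1}\cdots\psi_{w_n}$, where juxtaposition of maps means composition. Its linear part is $\beta_wO_w$, with $\beta_w>0$ and $O_w$ orthogonal. The maps $\phi_u$ are defined in the same way. A system is homogeneous if all its ratios are equal. Let $\beta_{\min}=\min_j\beta_j$, and let $B(y,r)$ denote the open ball. For $0<r<1$ set
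\[
\cW_r=\{w_1\dots w_n:\ \beta_{w_1\dots w_n}\le r<\beta_{w_1\dots w_{n-1}}\},
\]
\[
\cN(y,r)=\{\psi_w:\ w\in\cW_r,\ \psi_w(E)\cap B(y,r)\ne\emptyset\}.
\]
The elements of $\cN(y,r)$ are maps, so words defining the same map are counted once. The images of $E$ under these maps cover $E\cap B(y,r)$. The function $y\mapsto\#\cN(y,r)$ is lower semicontinuous, and
\begin{equation}\label{eq:incl}
\psi_w\,\cN(y,r)\subseteq\cN(\psi_w(y),\beta_wr).
\end{equation}
We say that $\Psi$ satisfies the WSC if $\sup_{y,r}\#\cN(y,r)<\infty$; see \cite{Ze} for other formulations. The OSC implies this by the usual comparison of volumes. After rescaling, we assume $\diam E<1/2$.

Let $\mathcal C=\{\sum_jt_j\log\beta_j: t_j\in\mathbb{Q},\ t_j\ge0\}$, so that \eqref{eq:conj} says $\log\alpha_i\in\mathcal C$. The next reduction is a variant of one in \cite{Sh,Wu}.

\begin{Lemma}\label{reduce}
In both theorems we may assume that $\Phi$ consists of two orientation preserving maps with distinct fixed points and a common ratio $\alpha$, and that $\alpha$ is smaller than any given constant depending on $\Psi$.
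\end{Lemma}

\head{Proof} Fix $i$, let $x$ be the fixed point of $\phi_i$, and choose $\phi_j$ with a different fixed point. The maps $\phi_i^{2n}\phi_j^2$ and $\phi_j^2\phi_i^{2n}$ send $F$ into shrinking neighbourhoods of $x$ and of $\phi_j^2(x)\neq x$. For large $n$ they form a system of the required kind, whose attractor lies in $F$. The special case then gives $\log\alpha_i+\frac1n\log\alpha_j\in\mathcal C$ for all large $n$. A finitely generated cone in a finite dimensional vector space over $\mathbb{Q}$ is defined by finitely many non-strict $\mathbb{Q}$-linear inequalities. Letting $n\to\infty$ in each of them gives $\log\alpha_i\in\mathcal C$. \done

\begin{Lemma}\label{segment}
Assume the WSC. Suppose that for every $P$ there are $y_0,\dots,y_P\in E$ and $v\ne0$ with $|y_j-y_0-jv|\le|v|$ for all $j$. Then $E$ contains a segment.
\end{Lemma}

\head{Proof} For $P\ge2$ let $r=P|v|\le2\diam E<1$. The points $y_0,\dots,y_{P-2}$ lie in $B(y_0,r)$. The similarities $(\psi-y_0)/r$, $\psi\in\cN(y_0,r)$, are bounded in number and range over a fixed compact set of similarities. Along a subsequence $P\to\infty$ they converge to similarities $g_1,\dots,g_M$, and $v/|v|$ converges to some $e$. Then $[0,1]e\subseteq\bigcup_jg_j(E)$. By Baire's theorem some $g_j(E)$ contains a segment. \done

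For a map $Q$ defined on $F$, write $|Q|_F=\max_{x\in F}|Q(x)|$.

\begin{Lemma}\label{quadric}
Suppose that $F\subset\R^{d'}$ lies in no affine hyperplane. Then $|\cdot|_F$ is a norm on the polynomial maps $Q:\R^{d'}\to\R^d$ of degree at most $2$. After replacing $\Phi$ by an iterate, for every such $Q$ there is a letter $i$ with $|Q|\ge\frac12|Q|_F$ on $\phi_i(F)$.
\end{Lemma}

\head{Proof} Let a scalar polynomial $Q$ of degree at most $2$ vanish on $F$, and let $x\in F$. On a cylinder $\phi_u(F)\ni x$ of diameter $r$ we have $\langle\nabla Q(x),z-x\rangle=O(r^2)$. The width of this cylinder in every direction is at least a constant times $r$, so $\nabla Q(x)=0$. Thus the affine map $\nabla Q$ vanishes on $F$, hence everywhere, and $Q=0$. This proves the first assertion. By equivalence of norms, every $Q$ is $C|Q|_F$-Lipschitz on $F$. Take an iterate whose first level cylinders have diameter at most $1/(2C)$, and use one that contains a maximum point of $|Q|$. \done

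\subsection{Distances and entropy across scales}

\begin{Lemma}\label{kraft}
Fix a finite dimensional normed space and $0<\lambda\le1/2$. Define the depth of a pair $x\ne x'$ as the integer $\ell$ with $\lambda^{\ell+1}<|x-x'|\le\lambda^\ell$. There is $C_0>1$ such that if each point of a finite set $X$ forms pairs of at most $s$ different depths within $X$, then $\#X\le C_0^s$.
\end{Lemma}

\head{Proof} We use induction on $s$, the case $\#X\le1$ being trivial. Let $\lambda^{\ell+1}<\diam X\le\lambda^\ell$. Each point of $X$ is at distance more than $\lambda^{\ell+2}$ from some other point. Split $X$ into at most $C_0$ sets of diameter at most $\lambda^{\ell+2}$. Each of them satisfies the hypothesis with $s-1$. \done

The rest of this subsection is needed only for Theorem \ref{overlap}. Entropy $H$ and mutual information $I$ are taken in base $2$. Let $U$ be uniform on $[0,1]$ and independent of everything else; all entropies are conditional on $U$. For a real random variable $V$ and $\ell\ge0$ put
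\[
V_{(\ell)}=\lfloor2^\ell(V+U)\rfloor .
\]
This labels the \emph{cell of level $\ell$} containing $V$ in a randomly translated dyadic grid.

\begin{theorem}[{Kittle and Kogler \cite[Theorem 1.3]{KK}}]\label{KKthm}
For a finitely supported probability measure $\rho$ on $\R$, let
\[
\mathcal V(\rho)=\int_0^\infty\frac4{r^4}\int_\R\rho([a,a+r))\operatorname{Var}\big(\rho\,|\,[a,a+r)\big)\,da\,dr .
\]
Then $kH(\rho)-H(\rho^{*k})\le Ck^2\,\mathcal V(\rho)$ for all $k\ge1$, where $C$ is an absolute constant.
\end{theorem}

This is the case of identically distributed summands in their theorem, which is a quantitative form of \cite[Lemma 3.2]{OAI}.

Call two real numbers an \emph{$\ell$-pair} if their distance lies in $(2^{-\ell-1},2^{-\ell}]$. Let $\pi_\ell(\rho)$ be the least mass of a set of atoms of $\rho$ whose deletion leaves no $\ell$-pair of atoms.

\begin{Lemma}\label{pairs}
For $\rho$ as above and $k\ge1$,
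\begin{align}
kH(\rho)-H(\rho^{*k})&\le8Ck^2\sum_{\ell\in\mathbb Z}\pi_\ell(\rho),\label{eq:lower}\\
\sum_{\ell\ge1}\min\{k\pi_\ell(\rho),1\}&\le8H(\rho^{*k}).\label{eq:upper}
\end{align}
\end{Lemma}

\head{Proof} Let $B_\ell$ be an optimal set to delete. Every $\ell$-pair of atoms meets $B_\ell$. So for an interval $J$ of length $r$ and positive mass,
\[
\rho(J)\operatorname{Var}(\rho\,|\,J)=\frac1{2\rho(J)}\iint_{J^2}(x-x')^2\,d\rho\,d\rho\le\sum_{\ell:\,2^{-\ell-1}<r}4^{-\ell}\rho(B_\ell\cap J).
\]
Integration gives $\mathcal V(\rho)\le8\sum_\ell\pi_\ell(\rho)$, and \eqref{eq:lower} follows from Theorem \ref{KKthm}.

Now fix $\ell\ge1$. As long as an $\ell$-pair of atoms remains, subtract the smaller of its two masses from both atoms. Deleting the exhausted atoms leaves no $\ell$-pair, so the total mass subtracted is at least $\pi_\ell=\pi_\ell(\rho)$. Thus $\rho$ is a mixture in which uniform measures on $\ell$-pairs have weight at least $\pi_\ell$. Hence $\rho^{*k}$ is a mixture in which they have weight at least $1-(1-\pi_\ell)^k\ge\frac12\min\{k\pi_\ell,1\}$.

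An $\ell$-pair is always separated at level $\ell+1$, and lies in one cell of level $\ell-1$ with probability at least $1/2$. By concavity of conditional entropy, a variable $V$ with law $\rho^{*k}$ satisfies $H(V_{(\ell+1)}|V_{(\ell-1)})\ge\frac14\min\{k\pi_\ell,1\}$. The left hand sides sum to at most $2H(V)$. \done

\section{Proof of Theorem \ref{main}}

Apply Lemma \ref{reduce}, restrict to the affine hull of $F$, and pass to an iterate. We may then assume that $\Phi=\{\phi_1,\dots,\phi_q\}$ acts on $\R^{d'}$, has common ratio $\alpha\le1/2$ and satisfies the conclusion of Lemma \ref{quadric}, and that $0\in F$. Suppose that $\log\alpha\notin\mathcal C$. Then
\begin{equation}\label{eq:free}
\alpha^n\ne\beta_w\qquad\text{for all $n\ge1$ and all words $w$.}
\end{equation}
We shall verify the hypothesis of Lemma \ref{segment}, and so reach a contradiction.

Let $\mathcal A$ be the vector space of affine maps $\R^{d'}\to\R^d$ with the norm $|\cdot|_F$. Write $\|f\|$ for the operator norm of the linear part of $f$. Let $\cE$ be the set of non-constant $f\in\mathcal A$ with $f(F)\subseteq E$. It is non-empty and bounded.

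\head{Step 1: A stable way to magnify embeddings.}
For $f\in\cE$ let
\[
\mu(f)=\max\{\#\cN(f(x),r):\ x\in F,\ 0<r<1\}.
\]
Let $\mu_0$ be the minimum of $\mu$ on $\cE$, and let $\cE^*$ be the set where it is attained. By \eqref{eq:incl}, if $f\in\cE^*$ and $\psi_w^{-1}f\phi_u\in\cE$, then $\psi_w^{-1}f\phi_u\in\cE^*$.

We claim that there are $L\in\mathbb N$ and $\eps>0$ such that every $f\in\cE^*$ with $\|f\|<1$ admits a word $u$ of length $L$ and a word $w\in\cW_{\|f\|}$ with
\begin{equation}\label{eq:single}
E\cap B\big(f\phi_u(x),\eps\|f\|\big)\subseteq\psi_w(E)\qquad\text{for all }x\in F.
\end{equation}
(Under the SSC this is immediate.) Note that \eqref{eq:single} persists if $u$ is extended or $\eps$ is decreased.

Suppose that for each $n$ some $f_n$ violates the claim for $L=n$ and $\eps=1/n$. By the WSC, $f_n(F)$ is covered by sets $\psi_{w(n,j)}(E)$, $1\le j\le M$, each of which meets it, where $w(n,j)\in\cW_{\|f_n\|}$ and $M$ is independent of $n$. The maps $\psi_{w(n,j)}^{-1}f_n$ are bounded in $\mathcal A$ and their linear parts have norm at least $1$. Along a subsequence they converge to non-constant maps $h_j$, and $F\subseteq\bigcup_jh_j^{-1}(E)$. By Baire's theorem some $h_j$ maps a cylinder of $F$ into $E$. The definition of $\mu_0$ then gives $x_0\in F$ and $r$ with $\#\cN(h_j(x_0),r)\ge\mu_0$. By lower semicontinuity, there is a cylinder $\phi_u(F)\ni x_0$ such that for large $n$ in the subsequence, with $w=w(n,j)$,
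\[
\#\cN\big(\psi_w^{-1}f_n\phi_u(x),r\big)\ge\mu_0\qquad\text{for all }x\in F.
\]
Since $\mu(f_n)=\mu_0$, the inclusion \eqref{eq:incl} is an equality at these points. Hence $E\cap B(f_n\phi_u(x),\beta_wr)\subseteq\psi_w(E)$ for all $x\in F$. As $\beta_w\ge\beta_{\min}\|f_n\|$, this contradicts the choice of $f_n$ for large $n$, and proves the claim.

Increase $L$ so that $\alpha^L<\beta_{\min}$, and put
\[
\lambda=\alpha^{L+1},\qquad\cK=\{f\in\cE^*:\ \lambda\le\|f\|\le1\},\qquad\eps_0=\eps\alpha\lambda .
\]
The map $\psi_w^{-1}f\phi_u$ provided by the claim lies in $\cK$; in particular $\cK\neq\emptyset$. For each $f\in\cK$ and each letter $i$, apply the claim to $f\phi_i$ and fix one outcome. We get a word $u$ of length $L+1$ \emph{beginning with $i$}, and a word $w$, such that the operator $\cR_{f,i}h=\psi_w^{-1}h\phi_u$ on $\mathcal A$ has two properties: it sends $f$ into $\cK$, and it sends every $h\in\cE$ with $|h-f|_F<\eps_0$ into $\cE$.

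For $I\in\{1,\dots,q\}^n$ define $f_I\in\cK$ recursively by $f_\emptyset=f$ and $f_{Ji}=\cR_{f_J,i}f_J$. Let $\cR_{f,I}$ be the composition of the $n$ operators used. It has the form
\[
\cR_{f,I}h=\psi_{w(f,I)}^{-1}\,h\,\phi_{u(f,I)},
\]
where $u(f,I)$ and $w(f,I)$ are the concatenations of the words used. Comparing norms,
\begin{equation}\label{eq:ratio}
\frac{\|f_I\|}{\|f\|}=\frac{\lambda^n}{\beta_{w(f,I)}},\qquad\text{so}\qquad\lambda^{n+1}\le\beta_{w(f,I)}\le\lambda^{n-1}.
\end{equation}
Thus $\cR_{f,I}$ is $\lambda^{-n-1}$-Lipschitz. Applying this to the prefixes of $I$ in turn, we obtain
\begin{equation}\label{eq:stable}
h\in\cE,\quad|h-f|_F<\eps_0\lambda^{n+1}\qquad\Longrightarrow\qquad\cR_{f,I}h\in\cE .
\end{equation}

\head{Step 2: Large coincidences are rare.}
We show that for every $n$ there are an open set $\mathcal U_n\subset\R$ and $r_n>0$ with the following properties.
\begin{enumerate}
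\item[(a)] For every $f\in\cK$ and every infinite word $\omega$, at most $T/4+O_n(1)$ of the integers $0\le j<T$ satisfy $\|f_{\omega_1\dots\omega_{2nj}}\|\in\mathcal U_n$.
\item[(b)] Let $f\in\cK$ with $\|f\|\notin\mathcal U_n$, and let $\mathcal I\subseteq\{1,\dots,q\}^n$. If $\beta_{w(f,I)}$ is constant on $\mathcal I$ and $\diam\{f_I:I\in\mathcal I\}\le r_n$, then $\#\mathcal I\le(q-1)^n$.
\end{enumerate}

Consider sets $\mathcal P$ of pairs $(u,w)$ with $|u|=n(L+1)$ and $\beta_w\ge\lambda^{n+1}$. There are finitely many such sets. Call $\mathcal P$ \emph{rigid} if $\beta_w$ is constant on it and no non-zero polynomial of degree at most $2$ vanishes at all its points $\phi_u(0)$. A \emph{solution} of $\mathcal P$ is a map $f\in\mathcal A$ for which $\psi_w^{-1}f\phi_u$ is the same for all $(u,w)\in\mathcal P$. If $f$ and $f'$ solve a rigid set, then
\[
|(f-f')(\phi_u(0))|=\beta_w\,\big|\psi_w^{-1}f\phi_u(0)-\psi_w^{-1}f'\phi_u(0)\big|
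\]
is constant on $\mathcal P$. By rigidity the polynomial $|f-f'|^2$ is constant, so $f$ and $f'$ have the same linear part. Hence there is a finite non-empty set $A_n$ that contains $\|f\|$ for every solution $f$ of every rigid set.

Take any $4\#A_n$ consecutive terms of the sequence of norms in (a). By \eqref{eq:ratio} and \eqref{eq:free}, the quotient of any two of them lies in a finite set that depends only on $n$ and does not contain $1$. So these terms are $\kappa_n$-separated for some $\kappa_n>0$. Let $\mathcal U_n$ be the open $\kappa_n/2$-neighbourhood of $A_n$. It contains at most $\#A_n$ of the terms, which proves (a).

For (b), let $Q\ne0$ have degree at most $2$, and let $|J|<n$. By Lemma \ref{quadric} applied to $Q\phi_{u(f,J)}$, there is a letter $i$ such that $Q(\phi_{u(f,I)}(0))\ne0$ whenever $I$ begins with $Ji$. So $Q(\phi_{u(f,I)}(0))=0$ for at most $(q-1)^n$ words $I$ of length $n$. Consequently, if $\#\mathcal I>(q-1)^n$ and $\beta_{w(f,I)}$ is constant on $\mathcal I$, then $\{(u(f,I),w(f,I)):I\in\mathcal I\}$ is rigid. If (b) failed for arbitrarily small $r_n$, a subsequence of the offending maps $f$ would share one rigid set and converge to a solution of it. The norm of this solution would lie outside $\mathcal U_n$, which is impossible.

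\head{Step 3: Near coincidences at many depths.}
Fix $\eta>0$. Given $f\in\cK$ and words $I,I'$ of equal length, call $I'$ a \emph{partner of $I$ at depth $\ell$} if
\[
\beta_{w(f,I')}=\beta_{w(f,I)},\qquad\|O_{w(f,I')}-O_{w(f,I)}\|\le\eta,\qquad\lambda^{\ell+1}<|f_{I'}-f_I|_F\le\lambda^\ell .
\]
Let $C_0$ be the constant of Lemma \ref{kraft} for $\mathcal A$ and $\lambda$, and fix $c>0$ with $C_0^c(q-1)<q$. We claim:

\smallskip
\emph{Given $\ell^-$, for every large $n$ there is $\ell^+\ge\ell^-$ such that, whenever $f\in\cK$ and $\|f\|\notin\mathcal U_n$, at least half of the words of length $n$ have partners at $cn$ or more depths in $[\ell^-,\ell^+]$.}
\smallskip

Choose $\ell^+$ with $2\lambda^{\ell^++1}\le r_n$. By \eqref{eq:ratio} the words $w(f,I)$ have length $O(n)$, so $\beta_{w(f,I)}$ takes $O(n^{\#\Psi})$ values. We can therefore split the words $I$ into $O_{\eta,\ell^-}(n^{\#\Psi})$ classes, on each of which $\beta_{w(f,I)}$ is constant, $O_{w(f,I)}$ varies by at most $\eta$, and $f_I$ varies by at most $\lambda^{\ell^-}$.

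Let $\mathcal I$ consist of the words in one class that have partners at fewer than $cn$ depths in $[\ell^-,\ell^+]$. Let $X$ be a maximal subset of $\{f_I:I\in\mathcal I\}$ whose distances all exceed $\lambda^{\ell^++1}$. All pairs in $X$ have depth in $[\ell^-,\ell^+]$, so $\#X\le C_0^{cn}$ by Lemma \ref{kraft}. By maximality and Step 2(b), $\#\mathcal I\le C_0^{cn}(q-1)^n$. The sum over all classes is less than $q^n/2$ for large $n$, as claimed.

\head{Step 4: Many near coincidences with a common target.}
Let $K,n_0,p$ be positive integers, and fix an integer $M\ge16qK/c$. Put $\ell_1^-=p+n_0$. For $j=1,\dots,M$ in turn, choose $n_j\ge n_0$ and $\ell_j^+$ by applying Step 3 to $\ell_j^-$, and put $\ell_{j+1}^-=\ell_j^++n_j+n_0$.

Fix $f\in\cK$, let $\omega$ have independent uniform letters, and write $f^t=f_{\omega_1\dots\omega_t}$. Let $t\ge0$ be a multiple of $2n_j$ and let $\ell\in[\ell_j^-,\ell_j^+]$. Call $(j,t,\ell)$ a \emph{switch} if, with respect to $f^t$, the word $I=\omega_{t+1}\dots\omega_{t+n_j}$ has a partner $I'$ at depth $\ell$ for which $\Delta=(f^t)_{I'}-(f^t)_I$ satisfies
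\begin{equation}\label{eq:visible}
|\Delta|\ge\tfrac12|\Delta|_F\qquad\text{on }\phi_{\omega_{t+n_j+1}}(F).
\end{equation}
The \emph{block} of the switch is $(t,t+n_j]$, and its \emph{target} is $t+n_j+\ell$.

Condition on $\omega_1\dots\omega_t$, and suppose that $\|f^t\|\notin\mathcal U_{n_j}$. By Step 3 and Lemma \ref{quadric}, the expected number of $\ell$ for which $(j,t,\ell)$ is a switch is at least $cn_j/(2q)$. By Step 2(a), for large $T$ at least $T/(4n_j)$ of the multiples $t<T$ of $2n_j$ have $\|f^t\|\notin\mathcal U_{n_j}$. So the expected number of switches with $t<T$ is at least $cMT/(8q)\ge2KT$. For large $T$ their targets lie in $[1,2T]$. We may thus fix $\omega$ having $K$ switches with one target, which we write as $N+p$.

The blocks of these switches are separated by gaps of length at least $n_0$. For equal $j$, this holds because the values of $t$ are distinct multiples of $2n_j$. For switches $(j,t,\ell)$ and $(j',t',\ell')$ with $j<j'$, we have $t-(t'+n_{j'})=\ell'-\ell-n_j\ge n_0$. Each block also ends by time $N-n_0$, since $\ell\ge p+n_0$. List the blocks in increasing order as $(t_k,e_k]$, $1\le k\le K$, with partners $I_k'$ and differences $\Delta_k$. Then
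\begin{equation}\label{eq:size}
\lambda^{N+p-e_k+1}<|\Delta_k|_F\le\lambda^{N+p-e_k}.
\end{equation}

\head{Step 5: Adding the displacements.}
Let $P$ be given. Choose $K$ so that any $K$ vectors in $\R^d$ of length at most $\lambda^{-1}$ include $P$ with mutual distances at most $\lambda^2/(4P)$. Let $C_1$ satisfy $\|h\|\diam F\le C_1|h|_F$ on $\mathcal A$. Choose $\eta,n_0,p$ with
\[
\lambda^{-1}(K\eta+C_1\lambda^{n_0})\le\frac{\lambda^2}{4P},\qquad K\lambda^{p-2}<\eps_0,
\]
and apply Steps 3 and 4.

The times $t_k,e_k$ cut $(0,N]$ into intervals. On such an interval $(s,s']$, the operator $\cR_{f^s,\,\omega_{s+1}\dots\omega_{s'}}$ takes $f^s$ to $f^{s'}$. For $S\subseteq\{1,\dots,K\}$, start from $f$ and apply these same operators in order, except that on the blocks with $k\in S$ we apply $\cR_{f^{t_k},I_k'}$. Let $h_S^s$ be the map obtained at an endpoint $s$. Since
\[
\psi_w^{-1}h\phi_u-\psi_w^{-1}h'\phi_u=\beta_w^{-1}O_w^{-1}(h-h')\phi_u ,
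\]
induction gives
\begin{equation}\label{eq:sum}
h_S^s-f^s=\sum_{k\in S,\ e_k\le s}\beta_{w_k}^{-1}O_{w_k}^{-1}\Delta_k\phi_{u_k}.
\end{equation}
Here $u_k$ and $w_k$ are the concatenations of the words used between times $e_k$ and $s$. Partners have equal ratios, so $\beta_{w_k}$ does not depend on $S$, and it satisfies \eqref{eq:ratio} with $n=s-e_k$. By \eqref{eq:size},
\[
|h_S^s-f^s|_F\le K\lambda^{N+p-s-1}<\eps_0\lambda^{N-s+1}.
\]
Now \eqref{eq:stable} shows, one interval at a time, that every $h_S^s$ is in $\cE$. Evaluating \eqref{eq:sum} for $s=N$ at $0\in F$, we get
\[
y_S:=f^N(0)+\sum_{k\in S}v_k^S\in E,\qquad\text{where } v_k^S=\beta_{w_k}^{-1}O_{w_k}^{-1}\Delta_k(\phi_{u_k}(0)).
\]

Put $v_k=v_k^{\{k\}}$. The word $u_k$ begins with $\omega_{e_k+1}$, so \eqref{eq:ratio}, \eqref{eq:visible} and \eqref{eq:size} give
\[
\tfrac12\lambda^{p+2}\le|v_k|\le\lambda^{p-1}.
\]
Changing $S$ moves $O_{w_k}$ by at most $K\eta$. Because of the gaps between blocks, it does not affect the first $n_0(L+1)$ letters of $u_k$. Therefore
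\[
|v_k^S-v_k|\le\lambda^{p-1}(K\eta+C_1\lambda^{n_0})\le\frac{\lambda^{p+2}}{4P}.
\]
By the choice of $K$, there are distinct $k_1,\dots,k_P$ such that each $v_{k_j}$ is within $\lambda^{p+2}/(4P)$ of $v=v_{k_1}$. Then $|v_{k_j}^S-v|\le|v|/P$ whenever $k_j\in S$. The points $y_j=y_{\{k_1,\dots,k_j\}}$, $0\le j\le P$, lie in $E$ and satisfy $|y_j-y_0-jv|\le|v|$. By Lemma \ref{segment}, $E$ contains a segment, contrary to our assumption. \done

\section{Proof of Theorem \ref{overlap}}

The box dimension of a self similar set equals its Hausdorff dimension \cite{Fa}. By Lemma \ref{reduce} we may take $F=\{\sum_{j\ge0}c_j\alpha^j:c_j\in\{0,1\}\}$, where $\alpha<\min\{\beta,1/3\}$ and
\[
s:=\dim_BE+\dim_BF<1 .
\]
As $F$ is symmetric and contains $\alpha F$, we have $aF+t\subseteq E$ for some $0<a\le1$ and $t\in\R$. Assume for a contradiction that $\vartheta=\log\beta/\log\alpha\in(0,1)$ is irrational.

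\head{Step 1: A stationary process.}
Write $\psi_j(x)=\pm\beta^{n_j}x+\psi_j(0)$. Let $D$ consist of $0$ and the numbers $\pm\psi_j(0)$, and let $E^*$ be the union of the sets $\pm\beta^iE$ for $0\le i<\max_j n_j$. Then $E\subseteq E^*\subseteq D+\beta E^*$.

Consider points $(\theta,\xi)$, where $\theta\in[0,1)=\R/\mathbb Z$ and $\xi_k=(b_k,\eps_k)\in D\times\{0,1\}$ for $k\ge0$. Let $\sigma$ subtract $\vartheta$ from $\theta$ and shift $\xi$, and let $\theta_k$ be the fractional part of $\theta-k\vartheta$. Call a point \emph{admissible} if for every $k$ we have $\sum_{i\ge0}b_{k+i}\beta^i\in E^*$, and $\eps_k=0$ unless $\theta_k<\vartheta$. Put
\[
X_n=\sum_{k<n}(b_k-\eps_k\alpha^{\theta_k})\beta^k,\qquad Y_n=\sum_{k<n}b_k\beta^k,\qquad Z=\lim_nX_n ,
\]
so that $Z=X_n+\beta^nZ\circ\sigma^n$. As $k$ runs over the indices with $\theta_k<\vartheta$, the number $\alpha^{\theta_k}\beta^k$ runs once over $\alpha^{\theta+j}$, $j\ge0$. Hence $Z\in E^*-\alpha^\theta F$ at admissible points.

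Let $W_n=(Y_n,\eps_0,\dots,\eps_{n-1})$. We construct a $\sigma$-invariant probability measure $\mathbb P$ on the admissible points with
\begin{equation}\label{eq:fibre}
H(W_n\,|\,\theta,Z)\ge\vartheta n\qquad\text{for all }n.
\end{equation}
For $x\in F$, the expansions of $ax+t\in E$ and of $ax$ give an admissible point with $Z=t$ and $\theta=\log a/\log\alpha\bmod1$. Let $\mathbb P_N$ be uniform on $2^{\vartheta N-O(1)}$ such points with distinct words $\eps_0\dots\eps_{N-1}$. Fix $0\le i<n$. Reveal $\xi_0,\dots,\xi_{i-1}$, and then $W_n\circ\sigma^j$ for $j=i,i+n,\dots$ in turn. At each stage, what has already been revealed determines $(\theta,Z)\circ\sigma^j$. The chain rule gives
\[
\sum_{j<N,\ j\equiv i\ (\mathrm{mod}\ n)}H_{\sigma^j\mathbb P_N}(W_n\,|\,\theta,Z)\ge\vartheta N-O(n).
\]
Sum over $i$. By concavity, $\frac1N\sum_{j<N}\sigma^j\mathbb P_N$ satisfies \eqref{eq:fibre} up to an error $O(n^2/N)$.

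Let $\mathbb P$ be a weak limit point of these averages. It is invariant, and $\theta$ is uniform under it because $\vartheta$ is irrational. Off the null set where $\theta\in\vartheta\mathbb Z+\mathbb Z$, the function $Z$ is continuous and limits of admissible points are admissible. So $\mathbb P$ is carried by admissible points, and $(W_n,\theta,Z)$ converges in law. The conditional entropy of a variable with values in a fixed finite set is upper semicontinuous under such convergence. This proves \eqref{eq:fibre}.

\emph{From now on all entropies and conditional probabilities are also conditioned on $\theta$.} By stationarity, $H_n=H(\xi_0,\dots,\xi_{n-1})$ has non-increasing increments. If $h$ is their limit, then $H_n+H_j-H_{n+j}\le H_n-nh=o(n)$. In other words,
\begin{equation}\label{eq:blocks}
\begin{gathered}
\text{the mutual information between $n$ consecutive symbols and}\\
\text{an adjacent block of any length, on either side, is $o(n)$ uniformly.}
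\end{gathered}
\end{equation}

\head{Step 2: Many scales carry close pairs.}
Let $G_n$ be the set of $\theta$ over which any two admissible points with different words $\eps_0\dots\eps_{n-1}$ have values of $X_n$ more than $2^{-C_2n}$ apart. Such a difference has the form $y-\alpha^\theta z$. Here $(y,z)$ belongs to a set of size $2^{O(n)}$ that is independent of $\theta$, and $|z|\ge\alpha^n/2$. So for a large constant $C_2$, the complement of $G_n$ has measure at most $2^{-n}$.

Let $\rho$ be the conditional law of $X_n$ given $(\theta,Z)$, and put
\[
p_\ell=p_\ell(n)=\mathbb E\big[1_{G_n}(\theta)\,\pi_\ell(\rho)\big],\qquad\ell_n=\lceil n\log_2(1/\beta)\rceil .
\]
The support of $\rho$ has diameter $O(\beta^n)$, so $p_\ell=0$ for $\ell<\ell_n-O(1)$. We claim that there is $\delta>0$ with
\begin{equation}\label{eq:many}
\liminf_{n\to\infty}\ \frac1n\sum_\ell(p_\ell-\delta)^+>0 .
\end{equation}

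For $\theta\in G_n$ the value of $X_n$ determines $W_n$. Hence $\mathbb E[1_{G_n}H(\rho)]\ge\vartheta n-o(n)$ by \eqref{eq:fibre}. For fixed $\theta$, a sum of $k$ values of $X_n$, or of $Y_n$, has at most $(k+1)^{2n\#D}$ possible values. So \eqref{eq:lower}, with one large $k$, gives $\sum_\ell p_\ell\ge cn$ for some $c>0$ and all large $n$.

If $\theta\in G_n$ and $\ell\ge C_2n$, the two members of an $\ell$-pair of atoms of $\rho$ have the same word $\eps_0\dots\eps_{n-1}$. Their values of $Y_n$ then form an $\ell$-pair. Thus $p_\ell\le\pi_\ell(\rho')$, where $\rho'$ is the unconditional law of $Y_n$. Applying \eqref{eq:upper} to $\rho'$, and bounding the terms with $\ell<C_2n$ trivially, we get for every $k$
\[
\sum_\ell\min\{p_\ell,1/k\}=O\Big(\frac{n\log(k+1)}k\Big).
\]
For large $k$ this is less than $cn/2$, and \eqref{eq:many} holds with $\delta=1/k$. The remaining steps contradict \eqref{eq:many}.

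\head{Step 3: The law of $Z$ is sparse at every small scale.}
Let $\nu$ be the law of $Z$ given $\theta$, and fix $s<s'<1$. Given $m$, call a cell $J$ of level $\ell$ \emph{heavy} if $\nu(J)\ge2^{-s'm}\nu(\widehat J)>0$, where $\widehat J\supseteq J$ is the cell of level $\ell-m$. We claim that
\begin{equation}\label{eq:heavy}
\lim_{m\to\infty}\liminf_{\ell\to\infty}\ \mathbb P(Z\text{ lies in a heavy cell of level }\ell)=1 .
\end{equation}

Write $[V]_r=\lfloor V/r+U\rfloor$. The entropy of $[V]_r$ does not change when $V$ is translated, so $H([Z]_{\beta r}|\xi_0)=H([Z\circ\sigma]_r|\xi_0)$. By stationarity,
\[
H([Z]_{\beta r})-H([Z]_r)=I(\xi_0;[Z]_{\beta r})-I(\xi_0;[Z\circ\sigma]_r).
\]
As $r\to0$ this tends to $I(\xi_0;Z)-I(\xi_0;Z\circ\sigma)$, which we write as $\tau\log_2(1/\beta)$. Hence
\[
H(Z_{(m)})=\tau m+o(m),\qquad\limsup_{\ell\to\infty}H(Z_{(\ell)}|Z_{(\ell-m)})\le\tau m+O(1).
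\]

Let $j$ be least with $\beta^j\le2^{m-\ell}$, and put $\Xi=(\xi_0,\dots,\xi_{j-1})$ and $Z'=Z\circ\sigma^j$. Up to $O(1)$ choices, $\Xi$ determines $Z_{(\ell-m)}$, and the $O(m)$ symbols following $\Xi$ determine $Z'_{(m)}$. Given $\Xi$, the labels $Z_{(\ell)}$ and $Z'_{(m)}$ determine each other up to $O(1)$ choices. So \eqref{eq:blocks} gives $H(Z_{(\ell)}|Z_{(\ell-m)},\Xi)\ge\tau m-o(m)$. For $\ell$ large in terms of $m$, it follows that
\[
\mathbb E\log_2\frac{\mathbb P(Z_{(\ell)}\,|\,Z_{(\ell-m)},\Xi)}{\mathbb P(Z_{(\ell)}\,|\,Z_{(\ell-m)})}=I(\Xi;Z_{(\ell)}\,|\,Z_{(\ell-m)})=o(m),
\]
where the probabilities are those of the observed value of $Z_{(\ell)}$. The negative part of the logarithm has expectation $O(1)$. By Markov's inequality, the quotient is at most $2^{(s'-s)m/2}$ with probability $1-o(1)$.

Since $Z'\in E^*-\alpha^{\theta_j}F$, the label $Z_{(\ell)}$ has at most $2^{sm+o(m)}$ possible values given $\Xi$. So the numerator is at least $2^{-(s+s')m/2}$ with probability $1-o(1)$. When both events occur the denominator is at least $2^{-s'm}$. This proves \eqref{eq:heavy}.

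\head{Step 4: Two information estimates.}
Let $T=Z-X_n=\beta^nZ\circ\sigma^n$. Then
\begin{equation}\label{eq:info}
I(X_n;T)=o(n),\qquad I(X_n;Z\,|\,Z_{(\ell_n)})=o(n).
\end{equation}
The first estimate follows from \eqref{eq:blocks}. For the second, note that $H(X_n|Z)$ is subadditive, so it equals $\gamma n+o(n)$ for some $\gamma$. Fix $k$, and choose $\ell$ with $H(X_k|Z_{(\ell)})\le H(X_k|Z)+1$. If $j\le n-O_\ell(1)$, then $X_j$ and $Z_{(\ell_n)}$ determine $(Z\circ\sigma^j)_{(\ell)}$ up to two choices. Hence
\[
H(X_{j+k}\,|\,X_j,Z_{(\ell_n)})\le H(X_k|Z)+2 .
\]
Summing over the multiples $j$ of $k$ gives $H(X_n|Z_{(\ell_n)})\le\frac nk(H(X_k|Z)+2)+O_k(1)$. As $k$ is arbitrary, $H(X_n|Z_{(\ell_n)})\le\gamma n+o(n)$, which is the second estimate.

\head{Step 5: Few scales carry close pairs.}
Let $\delta$ be as in \eqref{eq:many}. Fix a large $m$, put $\eta=2^{-m}/24$, and fix $M>m$ with $2^{1-M}/\eta\le\delta/2$. Given $\theta$, let $\nu^x$ be the law of $Z$ conditioned on $X_n=x$. Let $\zeta^x$ be the law of $T+x$, \emph{not} conditioned on $X_n$. A subscript $Q$ denotes normalized restriction to $Q$.

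Let $\ell\ge\ell_n+M$, and let $Q$ be a cell of level $\ell-M$. Call $(Q,x)$ \emph{good} if $\nu^x(Q)>0$ and:
\begin{enumerate}
\item[(i)] the union $A$ of the heavy cells of level $\ell$ has $\nu_Q(A)\ge1/2$;
\item[(ii)] the first and last cells of level $\ell$ in $Q$ have total $\nu_Q$-mass at most $\eta$;
\item[(iii)] $\nu_Q$ and $\zeta^x_Q$ differ by at most $\eta$ on every union of cells of level $\ell+M$.
\end{enumerate}

Take for $Q$ the cell containing $Z$, and take $x=X_n$. If $m$ and then $n$ are large, (i) fails with probability at most $\delta/2$, by \eqref{eq:heavy} and Markov's inequality. Since the grid is random, (ii) fails with probability at most $2^{1-M}/\eta\le\delta/2$.

For (iii), consider the relative entropies of $\nu^x_Q$ with respect to $\nu_Q$ and to $\zeta^x_Q$, computed on the cells of level $\ell+M$. Their expectations are, respectively,
\[
I(X_n;Z_{(\ell+M)}\,|\,Z_{(\ell-M)})\qquad\text{and}\qquad I(X_n;T_{(\ell+M)}\,|\,T_{(\ell-M)}).
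\]
The second identity holds because translating by $x$ preserves the distribution of the grid. By the chain rule and \eqref{eq:info}, the sums of these quantities over $\ell\ge\ell_n+M$ are at most $2M\cdot o(n)$. By the inequalities of Pinsker and Markov, the probabilities $q_\ell$ that (iii) fails satisfy $\sum_\ell q_\ell=o(n)$.

We now show that if $(Q,x)$ and $(Q,x+v)$ are both good, then $v\notin(2^{-\ell-1},2^{-\ell}]$. Suppose otherwise. By (ii) and (iii), $\zeta^x_Q$ gives mass at least $1-2\eta$ to $Q\cap(Q-v)$, and $\zeta^{x+v}_Q$ gives mass at least $1-2\eta$ to $Q\cap(Q+v)$. Their normalized restrictions to these two intervals are translates of each other. So $\zeta^{x+v}_Q(B+v)\ge\zeta^x_Q(B)-4\eta$ for every Borel set $B$. Write $B^{[r]}$ for the closed $r$-neighbourhood of $B$. Using (iii) twice,
\[
\nu_Q\big(B^{[2^{1-\ell-M}]}+v\big)\ge\nu_Q(B)-6\eta .
\]
Iterating from $B=A$ and using (i), we get
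\[
\nu_Q\big(A^{[2^{-\ell}]}+jv\big)\ge\tfrac14\qquad\text{for }0\le j<2^m .
\]
A cell of level $\ell-m$ contains at most $2^{s'm}$ heavy cells. So each point lies in $O(2^{s'm})$ of these $2^m$ sets, with an absolute implied constant. This is impossible for large $m$.

Thus, given $\theta$, $Z$ and $U$, deleting the atoms $x$ of $\rho$ for which $(Q,x)$ is not good leaves no $\ell$-pair. Hence $p_\ell\le\delta+q_\ell$ for $\ell\ge\ell_n+M$. Only $M+O(1)$ other levels have $p_\ell\neq0$. Therefore $\sum_\ell(p_\ell-\delta)^+=o(n)$, contradicting \eqref{eq:many}. \done

\section{Concluding remarks}

\begin{enumerate}
\item Conjecture \ref{conj} was stated with no separation condition, and we have not proved it in that generality. On the line, what remains are the systems $\Psi$ that fail the WSC and have either $\dim_HE=1$ or two logarithmically incommensurable ratios. The obstacle in the latter case is Step 2 of Section 4: we do not know that the close pairs are confined to $O(n)$ scales. For $d\ge2$ we have no result without the WSC.

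\item It would be interesting to know whether the Diophantine condition can also be removed from the intersection bound of \cite{SU}. Section 3 does not give this, since it uses that every branch of the tree consists of embeddings of the whole of $F$.
\end{enumerate}

\begin{thebibliography}{99}
\small
\bibitem{A} A. Algom, Affine embeddings of Cantor sets on the line, \emph{J. Fractal Geom.} 5 (2018).
\bibitem{A2} A. Algom, Affine embeddings of Cantor sets in the plane, \emph{J. Anal. Math.} 140 (2020).
\bibitem{AHW} A. Algom, M. Hochman and M. Wu, New results on embeddings of self-similar sets via renormalization, \emph{Proc. Lond. Math. Soc.} 133 (2026), e70177.
\bibitem{Ba} S. Baker, New dimension bounds for $\alpha\beta$ sets, arXiv:2102.05979.
\bibitem{BV} E. Breuillard and P. Varj\'u, On the dimension of Bernoulli convolutions, \emph{Ann. Probab.} 47 (2019).
\bibitem{EKM} M. Elekes, T. Keleti and A. M\'ath\'e, Self-similar and self-affine sets: measure of the intersection of two copies, \emph{Ergodic Theory Dynam. Systems} 30 (2010).
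\bibitem{Fa} K. Falconer, Dimensions and measures of quasi self-similar sets, \emph{Proc. Amer. Math. Soc.} 106 (1989).
\bibitem{FHR} D.-J. Feng, W. Huang and H. Rao, Affine embeddings and intersections of Cantor sets, \emph{J. Math. Pures Appl.} 102 (2014).
\bibitem{FL} D.-J. Feng and K.-S. Lau, Multifractal formalism for self-similar measures with weak separation condition, \emph{J. Math. Pures Appl.} 92 (2009).
\bibitem{FW} D.-J. Feng and Y. Wang, On the structures of generating iterated function systems of Cantor sets, \emph{Adv. Math.} 222 (2009).
\bibitem{FX} D.-J. Feng and Y. Xiong, Affine embeddings of Cantor sets and dimension of $\alpha\beta$-sets, \emph{Israel J. Math.} 226 (2018).
\bibitem{FHOR} J. Fraser, A. Henderson, E. Olson and J. Robinson, On the Assouad dimension of self-similar sets with overlaps, \emph{Adv. Math.} 273 (2015).
\bibitem{Fu} H. Furstenberg, Intersections of Cantor sets and transversality of semigroups, in \emph{Problems in Analysis}, Princeton Univ. Press, 1970.
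\bibitem{KK} S. Kittle and C. Kogler, The exact overlaps conjecture for self-similar measures on the real line, arXiv:2610.10511.
\bibitem{OAI} OpenAI, The entropy-rate dimension formula for self-similar measures on the line, preprint 148, github.com/openai/math, 2026.
\bibitem{Sc} A. Schief, Separation properties for self-similar sets, \emph{Proc. Amer. Math. Soc.} 122 (1994).
\bibitem{Sh} P. Shmerkin, On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions, \emph{Ann. of Math.} 189 (2019).
\bibitem{SU} P. Shmerkin and S. Usuki, Markov-driven self-similar measures and non-homogeneous slicing, arXiv:2611.00962.
\bibitem{Wu} M. Wu, A proof of Furstenberg's conjecture on the intersections of $\times p$- and $\times q$-invariant sets, \emph{Ann. of Math.} 189 (2019).
\bibitem{Ze} M. Zerner, Weak separation properties for self-similar sets, \emph{Proc. Amer. Math. Soc.} 124 (1996).
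\end{thebibliography}

\end{document}
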